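\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{definition}
\newtheorem{Def}{Definition}[subsection]
\theoremstyle{plain}
\newtheorem{Pro}[Def]{Proposition}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{The}[Def]{Theorem}
\newtheorem{Cor}[Def]{Corollary}
\theoremstyle{remark}
\newtheorem{Exa}[Def]{Example}

\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ori}{or}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Heis}{Heis}
\newcommand{\Zp}{\overline{\mathbb Z}[\frac1p]}
\newcommand{\bG}{\mathbf G}\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}\newcommand{\bM}{\mathbf M}
\newcommand{\bS}{\mathbf S}\newcommand{\bT}{\mathbf T}
\newcommand{\bB}{\mathbf B}\newcommand{\bP}{\mathbf P}
\newcommand{\fh}{\mathfrak h}\newcommand{\fl}{\mathfrak l}
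\newcommand{\fn}{\mathfrak n}\newcommand{\ft}{\mathfrak t}
\newcommand{\sV}{\mathsf V}\newcommand{\sW}{\mathsf W}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\BT}{\mathcal B}\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\simto}{\xrightarrow{\ \sim\ }}

\title{Jordan decomposition in positive depth over $\overline{\mathbb Z}[\frac1p]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The positive depth representations of a $p$-adic reductive group over $\Zp$ decompose according to the leading classes of their Moy--Prasad types. For $p\geq5$, and for most groups when $p=3$, we prove that a summand whose class is not isolated is equivalent to a product of summands attached to proper twisted Levi subgroups. The class need not come from a character, and $p$ may divide the order of the Weyl group. At good primes, every block is thereby reduced to one that has depth $0$ on all simple factors except those of type $A_{n-1}$ with $p\mid n$.
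\end{abstract}

\maketitle

\section{Main results}

Let $\bG$ be a connected reductive group over a non-archimedean local field of residue characteristic $p$, and let $G$ be its group of rational points. Let $R$ be a commutative $\Zp$-algebra. This paper contains two theorems on the category $\Rep_R(G)$ of smooth $RG$-modules. We give their statements, and then describe where they come from and how they compare with earlier work.

The simply connected cover of the derived group of $\bG$ is a product of Weil restrictions of absolutely almost simple groups $\bH$. We call these $\bH$ the \emph{simple factors} of $\bG$. A representation of $G$ can be pulled back to each of the corresponding groups $H$. We always assume the following.
\begin{itemize}
\item[$(*)$] The prime $p$ is odd. If $p=3$, no simple factor is of type $G_2$ or a wildly ramified form of $D_4$.
\end{itemize}
Each simple factor is then tamely ramified over its own field of definition, although $\bG$ may be wildly ramified. For $p\geq5$ there is no condition on $\bG$.

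\begin{The}[Corollary \ref{cor:good}]\label{A}
Suppose that $p$ is good for $\bG$. Then $\Rep_R(G)$ is equivalent to a product of categories $\mathcal C_i$ of the following kind: $\mathcal C_i$ is a direct factor of $\Rep_R(M_i)$ for a twisted Levi subgroup $\bM_i$ of $\bG$, and its objects have depth $0$ on every simple factor of $\bM_i$ other than those of type $A_{n-1}$ with $p\mid n$.
\end{The}

This comes from iterating a more precise result, which also holds at bad primes. Fix a simple factor $\bH$, with absolute Weyl group $W$. A Moy--Prasad type of $H$ of depth $r>0$ has a \emph{leading class} $c$. This is the $W$-orbit of an element $\xi$ in the degree $-r$ piece of the dual of a Cartan subalgebra. Each class cuts out a direct factor $\Rep^c_R(G)$, see \ref{ss:classes}. We call $c$ \emph{isolated} if the stabilizer $W_\xi$ lies in no proper parabolic subgroup of $W$.

If $c$ is not isolated, let $\cP(c)$ be the set of pairs $(\bL,d)$ where $\bL$ is a tame twisted Levi subgroup of $\bH$, $d\subset c$ is a class for $\bL$, and $W_{\bL}$ is the smallest parabolic subgroup containing $W_\xi$ for $\xi\in d$. Such an $\bL$ determines a proper twisted Levi subgroup $\bM$ of $\bG$.

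\begin{The}[Theorem \ref{thm:main}]\label{B}
If $c$ is not isolated, there is an equivalence of $R$-linear categories
\[
\Rep_R^c(G)\simto\prod_{(\bL,d)\in\cP(c)/G}\Rep_R^d(M),
\]
compatible with extension of scalars in $R$.
\end{The}

One may view this as a positive depth analogue of the Jordan decomposition of Bonnaf\'e and Rouquier \cite{BR} for finite reductive groups.

\medskip

Our starting point is the paper \cite{DL}, in which Dat and Lanard determine the depth $0$ blocks of a quasi-split group over $\Zp$ and match them with the components of the space of tame Langlands parameters. In positive depth, Dat's functoriality principle \cite{Da} predicts equivalences with blocks of smaller groups. Dat and Fintzen \cite{DF} have recently obtained a reduction to depth $0$ for the essentially tame part of the category. This part is the whole category when $\bG$ is tame and $p$ does not divide the order of the Weyl group. Over $\mathbb C$, the corresponding Hecke algebra isomorphisms are in \cite{AFMO}.

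These works are built on Yu's construction \cite{Yu}, in which the passage to a twisted Levi subgroup is governed by a generic \emph{character} of that subgroup. When $p$ divides $|W|$, there may be no such character.

\begin{Exa}
Take $\bH=\mathrm{Sp}_{2p}$, and a type represented by an element with characteristic polynomial $T^{2p}-\varpi^{-1}$, where $\varpi$ is a uniformizer. Its depth is $1/2p$. Since $p$-th roots of unity reduce to $1$, we may take $\xi=(a,\dots,a)$ with $a\neq0$. So $W_\xi$ is the symmetric group $\mathfrak S_p$, and $\bL$ is a ramified unitary group in $p$ variables. No tame torus has a character of depth $1/2p$, but Theorem \ref{B} applies.
\end{Exa}

The idea of descending a minimal $K$-type to the centralizer of its semisimple part goes back to Howe and Moy \cite{HM} for $\mathrm{GL}_n$. For inner forms of $\mathrm{GL}_n$, and for classical groups with $p$ odd, the theory of semisimple characters handles wild types by other means. It gives a reduction to depth $0$ in the first case \cite{Ch}, and the block decomposition in both \cite{HKSS}. We know of no earlier result like Theorem \ref{B} for general groups and arbitrary non-isolated classes.

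\subsection{Some applications}

Since $R$ is arbitrary, these equivalences match blocks over $\Zp$, over $\overline{\mathbb Z}_\ell$ and over $\mathbb C$, together with their centers and their simple objects. The good primes that divide the order of an exceptional Weyl group give the following cases.

\begin{Cor}\label{cor:E}
Let $\bG$ be of type $E_6$ with $p=5$, of type $E_7$ with $p\in\{5,7\}$, or of type $E_8$ with $p=7$. Every block of $\Rep_R(G)$ is equivalent to a block of a twisted Levi subgroup $M$ such that either the latter block has depth $0$ on all simple factors, or $\bM$ has type $A_4$, $A_4A_1$, $A_4A_2$, $A_6$ or $A_6A_1$.
\end{Cor}

The inverse equivalence also has an explicit description on representations compactly induced from types of $M$ (Proposition \ref{pro:ind}). This extends the inductive step of Yu's construction to wild representations of $M$.

\medskip

Here is an outline of the proof. A type $(x,\chi)$ of $L$ of class $d$ defines a Heisenberg module $\omega_{x,\chi}$ for a compact open subgroup $J_x$ of $H$. Unlike in Yu's setting, the symplectic form varies with $\chi$. We normalize all these modules at once, so that the spaces $\Hom_{J_x}(\omega_{x,\chi},\pi)$ form a coefficient system on the building of $\bL$. This system glues to a representation $\Psi(\pi)$ of $M$. We then show that $\Psi$ matches projective generators, by following intertwining operators along geodesics.

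Several ingredients adapt known ideas. The functorial form of the Weil representation is in the spirit of \cite{GH}, and the correction by a spinor norm comes from Fintzen, Kaletha and Spice \cite{FKS}. The gluing argument follows the pattern of \cite{MS,Wa}, on a refined building as in \cite{BKV}. The intertwining argument is modelled on \cite{Ad,Yu,KM}.

We do not treat $p=2$, nor the isolated classes that remain at bad primes and in type $A_{n-1}$ with $p\mid n$. We also do not prove compatibility with Fargues--Scholze parameters, which Cotner and Feng \cite{CF} have computed on inertia for Yu's representations.

\section{Groups over the residue field}

In this section, $k$ is a finite field of odd characteristic $p$. We write $\sgn$ for the quadratic character of $k^\times$ and fix a non-trivial character $\psi:k\to\Zp^\times$.

\subsection{Orientations}\label{ss:or}

For a finite set $A$, put $\ori(A)=\bigwedge^{|A|}R[A]$. An ordering of $A$ gives a generator, which depends on the ordering only up to sign. So $\ori(A)^{\otimes2}=R$ canonically. An exact sequence $0\to A'\to A\to A''\to0$ of abelian groups of odd order gives an isomorphism
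\begin{equation}\label{eq:or}
\ori(A')\otimes\ori(A'')\simto\ori(A)
\end{equation}
as follows: order $A'$ and $A''$, choose a set-theoretic section, and order $A$ lexicographically. The section does not matter, because translations of $A'$ are even permutations. A change of ordering of $A'$ or $A''$ has the same sign on both sides, because the orders are odd. These isomorphisms are functorial and associative.

If $\sW$ is a $k$-vector space, then $g\in\mathrm{GL}(\sW)$ acts on $\ori(\sW)$ by $\sgn(\det g)$. This is Zolotarev's lemma, and it can be checked on transvections and diagonal matrices.

\subsection{Heisenberg modules}

For a symplectic space $\sV$ over $k$, let $\Heis(\sV)$ be $k\times\sV$ with the law $(a,v)(a',v')=(a+a'+\frac12\langle v,v'\rangle,v+v')$. A \emph{Heisenberg module} is a module isomorphic to the Schr\"odinger model over $R$ with central character $\psi$. It is free of rank $|\sV|^{1/2}$. By Fourier inversion, its ring of $R$-linear endomorphisms is the $\psi$-part of $R[\Heis(\sV)]$.

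\begin{Pro}\label{pro:weil}
One can attach a Heisenberg module $\Omega(\sV)$ to each symplectic space $\sV$, and a free module $\Theta(\sQ)$ of rank one to each non-degenerate quadratic space $\sQ$, functorially with respect to isometries. The group $\mathrm O(\sQ)$ acts on $\Theta(\sQ)$ by signs. For each totally isotropic subspace $\sW$ there are isomorphisms
\[
\Omega(\sW^\perp/\sW)\otimes\ori(\sW)\simto\Omega(\sV)^{\sW},
\qquad\text{resp.}\qquad
\Theta(\sW^\perp/\sW)\otimes\ori(\sW)\simto\Theta(\sQ).
\]
They are functorial, and transitive for $\sW\subset\sW'$ via \eqref{eq:or}. The first one is equivariant under $k\times\sW^\perp$.
\end{Pro}

\begin{proof}
By Witt's theorem, it is enough to define these data on one standard space in each isometry class and on the members of a standard isotropic flag, and to check equivariance under the stabilizers. We orient $\sW_m=\langle e_1,\dots,e_m\rangle$ by iterating \eqref{eq:or}, starting from a fixed ordering of $k$.

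For $\sV=k^{2n}$ we take the Schr\"odinger model $R[k^n]$, on which $te_i$ acts by multiplication by $\psi(tx_i)$. It carries the Weil representation of $\mathrm{Sp}_{2n}(k)$, whose usual formulas have coefficients in $\Zp$. The $\sW_m$-invariants are the functions supported on $x_1=\dots=x_m=0$. They are identified with $R[k^{n-m}]$, transitively in $m$. The stabilizer of $\sW_m$ acts on them by the Weil representation of $\mathrm{Sp}_{2n-2m}(k)$ twisted by $\sgn(\det g|_{\sW_m})$. This is \cite[Thm.~2.4]{Ge}, with the sign restored as explained in \cite{Fi}. By \ref{ss:or}, it is the required equivariance.

For $\sQ$ we take a sum of standard hyperbolic planes and a fixed anisotropic space. We put $\Theta(\sQ)=R$, with $\mathrm O(\sQ)$ acting by $\sgn$ of the spinor norm. If $g$ stabilizes $\sW_m$, its spinor norm is $\det(g|_{\sW_m})$ times its spinor norm on $\sW_m^\perp/\sW_m$. So the identity maps of $R$ have the required properties.
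\end{proof}

\subsection{Very good primes}

The next lemma is needed only to pass from Theorem \ref{B} to Theorem \ref{A}. The use of smoothness in (2) follows McNinch \cite{Mc}.

\begin{Lem}\label{lem:vg}
Let $\mathsf H$ be a simply connected almost simple group over $\bar k$, with maximal torus $\mathsf T$ and Weyl group $W$. Assume that $p$ is very good for $\mathsf H$.
\begin{enumerate}
\item The stabilizer of a non-zero $\xi\in X^*(\mathsf T)\otimes\bar k$ lies in a proper parabolic subgroup of $W$.
\item Let $X\in\mathrm{Lie}(\mathsf H)^*$ vanish on a Borel subalgebra and be an eigenvector of a subgroup scheme $\mu\subset\mathsf T$. Then some cocharacter $\nu$ of $\mathsf H$ commutes with $\mu$ and satisfies $\lim_{t\to0}\nu(t)X=0$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Expanding $\xi$ in an $\mathbb F_p$-basis of $\bar k$, we see that $W_\xi$ fixes a non-zero element of $X^*(\mathsf T)\otimes\mathbb F_p$. View it as an element of order $p$ in the complex dual group, which is adjoint. Its centralizer is connected because $p$ is prime to the order of the fundamental group, and it is a Levi subgroup because $p$ is good. It is proper because the center is trivial.

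(2) We may assume $X\neq0$. Since $X$ is unstable, Kempf \cite{Ke} attaches to it a parabolic subgroup $\mathsf P$. Every maximal torus of $\mathsf P$ has a cocharacter contracting $X$ to $0$, and $\mathsf P$ contains the $\bar k$-points of the stabilizer $\mathsf N$ of the line $\bar kX$.

In very good characteristic the Lie algebra is self-dual, centralizers are smooth and nilpotent orbits are conical \cite{Ja}. So $\mathsf N$ is an extension of $\mathbb G_m$ by a smooth group. Hence it is smooth, and $\mu\subset\mathsf N\subset\mathsf P$ as group schemes. Choose a Borel subgroup $\mathsf B\supset\mathsf T$. The group $\mathsf P\cap\mathsf B$ is smooth, connected, solvable and of maximal rank. Its diagonalizable subgroup $\mu$ therefore lies in one of its maximal tori \cite[IV, \S2.3]{DG}. We take $\nu$ in that torus.
\end{proof}

\section{\texorpdfstring{$p$}{p}-adic groups}

Let $F$ be a non-archimedean local field with maximal ideal $\mathfrak p$ and residue field $k$ of odd characteristic $p$. We extend $\psi$ to a character of $F$ trivial on $\mathfrak p$. Let $\bH$ be a simply connected, absolutely almost simple and tamely ramified $F$-group, not of type $G_2$ if $p=3$. The group $G$ will only reappear in \ref{ss:fam}.

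\subsection{Filtrations}

A \emph{tame twisted Levi subgroup} $\bL$ of $\bH$ is an $F$-subgroup that becomes a Levi subgroup over a tame extension. We allow $\bL=\bH$. Its extended building $\BT(\bL)$ is a convex subset of $\BT(\bH)$. The weights of its maximal central torus $\bS$ give decompositions $\fh=\fl\oplus\fn$ and $\fh^*=\fl^*\oplus\fn^*$.

For $x\in\BT(\bL)$ we have the Moy--Prasad filtrations, which are compatible with these decompositions. We normalize the dual filtration by $\fl^*_{x,-t}=\{X:X(\fl_{x,t+})\subset\mathfrak p\}$, and we write $\fl_{x,t:t+}=\fl_{x,t}/\fl_{x,t+}$. We use the following standard facts, see \cite{MP}, \cite[\S1]{Ad}, \cite[\S\S1, 2, 5]{Yu} and \cite{KP}.
\begin{enumerate}
\item[(F1)] Buildings and positive depth subgroups over $F$ are obtained from those over a tame Galois extension by taking invariants, and so are the filtrations of Lie algebras and their duals. The groups and lattices attached to Galois-invariant positive concave functions have trivial $H^1$.
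\item[(F2)] Let $r>0$ and $t\in\{r,\frac r2+\}$. There is a canonical isomorphism $L_{x,t}/L_{x,r+}\simeq\fl_{x,t}/\fl_{x,r+}$. Through $\psi$, the characters of this group correspond to cosets in $\fl^*_{x,-r}$. Two such characters, at points $x$ and $y$, agree on $L_{x,t}\cap L_{y,t}$ if and only if their cosets meet.
\item[(F3)] On graded pieces of positive depth, commutators and the (co)adjoint action are given by the Lie bracket.
\end{enumerate}
Once a group is split, its building and filtrations extend compatibly to every finite extension of the field, tame or not.

\subsection{Leading classes}\label{ss:classes}

Let $X\in\fl^*(\bar F)$. A Borel subgroup $\bB$ of $\bL_{\bar F}$ is \emph{adapted} to $X$ if $X$ vanishes on the Lie algebra of its unipotent radical. Such a $\bB$ exists \cite[Lemma 3.3]{KW}. Restriction of $X$ then gives an element $X_{\bB}$ of the dual $\ft^*(\bar F)$ of the abstract Cartan algebra. Two Borel subgroups share a maximal torus, so the $W_{\bL}$-orbit $\ch_{\bL}(X)$ of $X_{\bB}$ does not depend on $\bB$. It is contained in $\ch_{\bH}(X)$.

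Let $r>0$ be rational. A \emph{class of depth $r$} for $\bL$ is a $W_{\bL}$-orbit in
\[
X^*(\bT)\otimes(\bar F_{\geq-r}/\bar F_{>-r}),
\]
where $\bT$ is a maximal torus and the subscripts refer to the valuation. Let $X\in\fl^*_{x,-r}$. Over a finite extension, an adapted Borel subgroup contains a maximal torus whose apartment contains $x$. So $\ch_{\bL}(X)$ has valuation at least $-r$, and it reduces to a class, the \emph{leading class} of $X$.

This class does not involve $x$. It also depends only on $X+\fl^*_{x,(-r)+}$. Indeed, we may take $x$ rational, and hence hyperspecial over a finite extension. The class is then obtained by applying the construction of $\ch$ to the reduction of a rescaling of $X$.

A \emph{type} of depth $r$ is a pair $(x,\chi)$ with $\chi\in\fl^*_{x,-r}/\fl^*_{x,(-r)+}$. We regard $\chi$ as a coset, as a linear form on $\fl_{x,r:r+}$, or as a character of $L_{x,r}$. The type is \emph{degenerate} if $\chi$ meets $\fl^*_{y,(-r)+}$ for some $y$. A type with non-zero class is not degenerate.

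Let $\Rep^c_R(L)$ consist of the modules generated by their eigenvectors for non-degenerate types of class $c$. Let $\Rep^0_R(L)$ be the depth $0$ category, whose objects are generated by their invariants under the groups $L_{x,0+}$. The following decomposition is essentially due to Moy and Prasad. Closely related invariants of types are studied in \cite{CDT,BC}.

\begin{Lem}\label{lem:dec}
We have $\Rep_R(L)=\Rep^0_R(L)\times\prod_c\Rep^c_R(L)$, where $c$ runs over the classes of all positive depths.
\end{Lem}

\begin{proof}
Consider the projective modules $\ind_{L_{x,0+}}^L1$, and $\ind_{L_{x,r}}^L\chi$ for $(x,\chi)$ non-degenerate. It suffices to show that they generate the category, and that there are no non-zero maps between those assigned to different factors.

By (F2), intertwining types of equal depth have the same class. Again by (F2), a type of depth $r$ that is trivial on $L_{x,r}\cap L_{y,r}$ for some $y$ is degenerate. This gives the orthogonality.

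If $V\neq0$, there is a least $r\geq0$ such that $V^{L_{x,r+}}\neq0$ for some $x$, and it is rational. This only uses the optimal points of \cite{MP}. If $r>0$, then $V$ has an eigenvector for a type $(x,\chi)$ of depth $r$. Suppose that $\chi$ meets $\fl^*_{y,(-r)+}$. Then this vector is fixed by $L_{z,r}$ for a suitable $z\in[x,y]$ near $x$, contradicting minimality.
\end{proof}

\begin{Pro}\label{pro:vg}
If $p$ is very good for $\bH$, then $\Rep^c_R(H)=0$ for every isolated class $c$.
\end{Pro}

\begin{proof}
By Lemma \ref{lem:vg}(1), an isolated class is zero. So let $X\in\fh^*_{x,-r}$ have zero class, with $x$ rational. We must find $y$ and $\varepsilon>0$ with $X\in\fh^*_{y,\varepsilon-r}$.

For fixed $\varepsilon$, such points $y$ form a closed convex set. By the fixed point theorem and (F1), we may therefore replace $F$ by a tame extension. So assume that $\bH$ is split and that $x=x_0+\lambda/N$ lies in the apartment of a split torus $\bT$. Here $x_0$ is hyperspecial, $\lambda\in X_*(\bT)$ and $Nr\in\mathbb Z$, the valuation being normalized on $F$.

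Over $F(\varpi^{1/N})$ the point $x$ is hyperspecial, with reductive quotient $\mathsf H$. The reduction $\bar X$ of $\varpi^rX$ vanishes on a Borel subalgebra, and it is an eigenvector of $\mu=\lambda(\mu_N)$. Let $\nu$ be given by Lemma \ref{lem:vg}(2). The connected centralizer of $\mu$ is generated by the torus and the root groups with $N\mid\langle\alpha,\lambda\rangle$. So it is the reductive quotient at $x$ over $F$. After an unramified extension and a conjugation by $H_{x,0}$, we may thus assume $\nu\in X_*(\bT)$. Then $y=x+\delta\nu$ works for small $\delta>0$.
\end{proof}

\subsection{The twisted Levi subgroup of an element}

From now on, $c$ is a non-isolated class of depth $r$ for $\bH$, and $s=r/2$. A pair $(\bL,d)$, with $\bL$ a Levi subgroup of $\bH_{\bar F}$ and $d\subset c$ a class for $\bL$, is \emph{minimal} if $W_{\bL}$ is the smallest parabolic subgroup containing $W_\xi$ for $\xi\in d$. Thus $\cP(c)$ is the set of minimal pairs in which $\bL$ is a tame twisted Levi subgroup.

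A minimal pair has two immediate properties. First, $\langle\xi,\alpha^\vee\rangle\neq0$ for every root $\alpha$ outside $\bL$, since otherwise $s_\alpha\in W_\xi$. Second, the stabilizer of $(\bL,d)$ in $\bH(\bar F)$ is $\bL(\bar F)$. Indeed, an element of the stabilizer can be modified by $\bL(\bar F)$ so that it normalizes $\bT$ and fixes $\xi$.

\begin{Lem}\label{lem:ad}
Let $(\bL,d)\in\cP(c)$, let $(x,\chi)$ be a type of $L$ of class $d$, and let $Y\in\chi$.
\begin{enumerate}
\item For all $t$, the map $A\mapsto\mathrm{ad}^*(A)Y$ is a bijection $\fn_{x,t}\to\fn^*_{x,t-r}$.
\item For $t>0$, every element of $\chi+\fn^*_{x,t-r}$ is $H_{x,t}$-conjugate to an element of $\chi$.
\end{enumerate}
\end{Lem}

\begin{proof}
(1) Over a finite extension, choose a Borel subgroup of $\bL$ adapted to $Y$, and in it a maximal torus whose apartment contains $x$. The map sends $\fn_{x,t}$ into $\fn^*_{x,t-r}$, and it is triangular in bases of weight vectors. Its diagonal entries are $\pm Y(\mathrm d\alpha^\vee(1))$, which have valuation exactly $-r$. Hence its inverse also respects the filtrations, over the extension and therefore over $F$.

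(2) Write the element as $Y_1+Z$, with $Y_1\in\chi$ and $Z\in\fn^*_{x,t-r}$. By (1), there is $A\in\fn_{x,t}$ with $\mathrm{ad}^*(A)Y_1=-Z$. By (F3), an element of $H_{x,t}$ with leading term $A$ carries $Y_1+Z$ into $Y_1+\fh^*_{x,(t-r)+}$. We repeat this and pass to the limit.
\end{proof}

\begin{Pro}\label{pro:levi}
Let $X\in\fh^*_{x,-r}$ have class $c$. There is a unique minimal pair $(\bL,d)$ such that $X\in\fl^*$ and $\ch_{\bL}(X)$ reduces to $d$. It belongs to $\cP(c)$, and $x\in\BT(\bL)$.
\end{Pro}

\begin{proof}
\emph{Existence.} Over a large finite extension $K$, choose $\bB$ adapted to $X$ and a maximal torus $\bT\subset\bB$ whose apartment contains $x$. Write $X=X_0+\sum_{\alpha>0}X_\alpha$ according to weights, and let $\xi$ be the reduction of $X_0$. Let $\bL_0\supset\bT$ be the Levi subgroup whose Weyl group is the smallest parabolic subgroup containing $W_\xi$.

The root element $u_\alpha(a)$ changes the coordinate $X_\alpha$ by $\pm aX_0(\mathrm d\alpha^\vee(1))$, and otherwise affects only components of greater height. If $\alpha$ is outside $\bL_0$, then $X_0(\mathrm d\alpha^\vee(1))$ has valuation $-r$. So $X_\alpha$ can be removed by an element $u_\alpha(a)$ that fixes $x$. By induction on the height, we get $u\in\bB(K)$ fixing $x$ with $u^{-1}X\in\fl_0^*$. Then $\bL={}^u\bL_0$ is a solution, and $x\in\BT(\bL_K)$.

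\emph{Uniqueness.} Let $\bL$ and $\bL'$ be two solutions. An element of $\ch_{\bH}(X)$, viewed on a given maximal torus, determines the Levi subgroup by minimality. So there is $g\in\bH(\bar F)$ with ${}^g\bL'=\bL$ and $\ch_{\bL}(gX)=\ch_{\bL}(X)$. It suffices to show that $g$ lies in every parabolic subgroup $\bP=\bL\mathbf U$ with Levi factor $\bL$.

Choose $\bB\subset\bP$ adapted to $X$, and put $\eta=X_{\bB}$. Use $\bP$ to view $W_{\bL}$ as a standard parabolic subgroup of $W$. Then $W_\eta\subset W_{\bL}$. For $Y\in\{X,gX\}$, let $\mathcal Z(Y)$ be the variety of Borel subgroups $\bB'$ adapted to $Y$ with $Y_{\bB'}=\eta$. It is projective and stable under $\bS$.

Suppose that $\bB'\in\mathcal Z(Y)$ is fixed by $\bS$. Then $\bB''=(\bB'\cap\bL)\mathbf U$ is adapted to $Y$, and $Y_{\bB''}\in W_{\bL}\eta$. So the relative position of $\bB'$ and $\bB''$ lies in $W_{\bL}W_\eta=W_{\bL}$, which means that $\bB'\subset\bP$.

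Now let $\bB'\in\mathcal Z(Y)$ be arbitrary, and let $\lambda\in X_*(\bS)$ have positive weights on $\mathbf U$. The limit of $\lambda(t)\bB'$ as $t\to0$ is an $\bS$-fixed point of $\mathcal Z(Y)$. By the Bruhat decomposition, it lies in the $\bP$-orbit of $\bB'$. Hence $\bB'\subset\bP$ again. Applying this to ${}^g\bB\in\mathcal Z(gX)$ gives $g\in\bP$.

\emph{Rationality.} Let $\bL_1$ be a conjugate of $\bL$ defined over $F^{\rm sep}$. Our solution gives a point of $\bH\times^{\bL_1}\fl_1^*$ above $X$. The map to $\fh^*$ is \'etale at this point, by Lemma \ref{lem:ad}(1) over $K$. So $\bL$ is defined over $F^{\rm sep}$, and by uniqueness over $F$.

\emph{Tameness.} Let $\bT$ now be a maximal $F$-torus of $\bL$. An element of wild inertia acts trivially on $\bar F_{\geq-r}/\bar F_{>-r}$. Since $\bH$ is tame, it acts on $X^*(\bT)$ by some $w\in W$. It preserves $d$ because $X$ is rational, so $w\in W_{\bL}W_\xi=W_{\bL}$. Thus wild inertia acts trivially on $X_*(\bS)$, and $\bL$ is a split Levi subgroup over a tame Galois extension $E$. We may assume $E\subset K$.

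Finally, the $\mathbf U(E)$-orbit of $x$ meets $\BT(\bL_E)$, while its $\mathbf U(K)$-orbit meets $\BT(\bL_K)$ only at $x$. So $x\in\BT(\bL_E)$, and $x\in\BT(\bL)$ by (F1).
\end{proof}

\subsection{Coefficient systems}\label{ss:coef}

Fix $(\bL,d)\in\cP(c)$ and put $\BT=\BT(\bL)$. Choose a tame Galois extension $E/F$ such that each apartment of $\BT$ lies in the apartment of a maximal $F$-torus of $\bL$ split over $E$. By affine roots we mean those of $\bH_E$ for such a torus.

For $x\in\BT$ we use Yu's groups \cite[\S\S1--2]{Yu}
\[
J_x=(L,H)_{x,(r,s)}\supset J_x^+=(L,H)_{x,(r,s+)}\supset J_x^{++}=(L,H)_{x,(r+,s+)}.
\]
Over $E$, the group $(L,H)_{x,(a,b)}$ is generated by $\bL(E)_{x,a}$ and the depth $b$ parts of the root groups outside $\bL$.

\begin{Lem}\label{lem:conv}
Let $z\in[x,y]\subset\BT$, and let $K_\bullet$ be one of the families $L_{\bullet,r}$, $L_{\bullet,r+}$, $J_\bullet$. Then
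\[
K_x\cap K_y\subset K_z=(K_z\cap K_x)(K_z\cap K_y).
\]
Moreover, $J_xJ_y\cap L=L_{x,r}L_{y,r}$.
\end{Lem}

\begin{proof}
In an apartment containing $x$ and $y$, the vector $y-x$ defines opposite parabolic $F$-subgroups $\mathbf Z\bar{\mathbf U}$ and $\mathbf Z\mathbf U$ of $\bH$. Each $K_z$ has an Iwahori factorization with respect to them. With a suitable labelling, as $z$ moves from $x$ to $y$ the $\bar U$-part decreases, the $Z$-part is constant and the $U$-part increases. This gives the first assertion. It also gives $J_xJ_y=(J_x\cap\bar U)(J_x\cap Z)(J_y\cap U)$. By uniqueness of the factors, an element of this set that commutes with $\bS$ has all three factors in $L$. We conclude using $J_z\cap L=L_{z,r}$.
\end{proof}

Subdivide $\BT$ into cells by the walls $\alpha=t$, where $\alpha$ is an affine root and $t\in\{0,s,r\}$. Write $x\preceq y$ if $x$ lies in the closure of the cell of $y$. For these values of $t$ we then have
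\[
\fh_{x,t+}\subset\fh_{y,t+}\subset\fh_{y,t}\subset\fh_{x,t}.
\]
The analogous inclusions hold for groups. In particular $J_x^{++}\subset J_y^{++}\subset J_y\subset J_x$. The \emph{star} $\{y:x\preceq y\}$ of $x$ is open and convex in each apartment containing $x$.

\begin{Pro}\label{pro:glue}
Let $(V_x)_{x\in\BT}$ be an $L$-equivariant family of $R$-modules, with transitive and equivariant maps $V_y\to V_x$ for $x\preceq y$. Assume that each of these maps is an isomorphism onto $V_x^{L_{y,r+}}$. Put $V=\varinjlim V_x$. Then the natural map $i_x:V_x\to V^{L_{x,r+}}$ is bijective for every $x$.
\end{Pro}

\begin{proof}
Let $e_x$ be the averaging idempotent of $L_{x,r+}$. For $a\preceq z$, we identify $V_z$ with $e_zV_a$. These idempotents commute on $V_a$, since $L_{a,r}/L_{a,r+}$ is abelian.

For comparable points $z,z'$, define $p_{z'z}:V_z\to V_{z'}$ to be the inclusion if $z'\preceq z$, and $e_{z'}$ if $z\preceq z'$. For arbitrary $x,y$, subdivide $[y,x]$ so that consecutive points are comparable, and let $p_{xy}:V_y\to V_x$ be the composite of these maps. It is unchanged by refining the subdivision. Lemma \ref{lem:conv} gives $e_xe_{z'}e_z=e_xe_z$ for $z'\in[z,x]$, and this has two consequences. First,
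\begin{equation}\label{eq:proj}
e_x\circ i_y=i_x\circ p_{xy}.
\end{equation}
Second, if $[y,x]$ lies in the star of a point $a$, then $p_{xy}$ is given by $e_x$ inside $V_a$.

Formula \eqref{eq:proj} shows that $i_x$ is surjective. For injectivity, it suffices to prove
\begin{equation}\label{eq:comp}
p_{xy}|_{V_{y'}}=p_{xy'}\qquad\text{whenever }y\preceq y',
\end{equation}
since the $p_{xy}$ then induce a left inverse of $i_x$. We may assume $x\neq y$, and we work in an apartment containing $x$ and the cell of $y'$. It is enough to treat $y'$ sufficiently close to $y$, because we can then apply that case at each point of the original segment $[y,y']$.

Choose points $y=z_0,z_1,\dots,z_n=x$ in order on $[y,x]$, such that each $[z_i,z_{i+1}]$ lies in the star of some point $a_i$, and such that for $0<i<n$ every wall through $z_i$ contains $[y,x]$. Let $z_i'$ be the corresponding points of $[y',x]$. For $y'$ close to $y$, we have $z_i\preceq z_i'$, and $[z_i',z_{i+1}']$ lies in the star of $a_i$.

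Let $\alpha$ be an affine root with $\alpha(z'_{i+1})>r\geq\alpha(z_{i+1})$. Then $i+1<n$ and $\alpha(z_{i+1})=r$. So $\alpha=r$ on $[y,x]$, and consequently $\alpha(z_i')>r$. With (F1) and (F2), this gives
\[
L_{z_{i+1},r+}\subset L_{z'_{i+1},r+}\subset L_{z_{i+1},r+}\,L_{z'_i,r+}.
\]
Thus $e_{z_{i+1}}$ and $e_{z'_{i+1}}$ agree on $V_{z'_i}\subset V_{a_i}$. In other words, $p_{z_{i+1}z_i}$ restricts to $p_{z'_{i+1}z'_i}$. Composing these identities yields \eqref{eq:comp}.
\end{proof}

\subsection{A system of Heisenberg modules}\label{ss:fam}

Let $G$ be a locally profinite group with continuous homomorphisms
\[
H\xrightarrow{\ \iota\ }G\longrightarrow\bH_{\rm ad}(F).
\]
We assume that the composite is the natural map, and that $\iota$ is $G$-equivariant for the resulting action of $G$ on $H$. Examples are $G=H$, and the group of points of any reductive group that has $\bH$ as a simple factor.

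Let $M\subset G$ be the preimage of $(\bL/Z(\bH))(F)$. It acts on $\BT$ and centralizes $\bS$. Since $G$ preserves the classes for $\bH$ and $M$ those for $\bL$, Lemma \ref{lem:dec} induces decompositions of $\Rep_R(G)$ and $\Rep_R(M)$. This defines the direct factors $\Rep^c_R(G)$ and $\Rep^d_R(M)$.

Put $\sV_x=\fn_{x,s:s+}$.

\begin{Lem}\label{lem:coord}
There are isomorphisms $J_x/J_x^{++}\simeq\fl_{x,r:r+}\times\sV_x$, where the right side has the law
\[
(a,v)(a',v')=(a+a'+\tfrac12[v,v']_{\fl},\,v+v').
\]
They are $M$-equivariant. For $x\preceq y$, the isomorphism at $y$ is induced by the one at $x$ on the subquotient $J_y/J_y^{++}$.
\end{Lem}

\begin{proof}
Work first over $E$. The group $J_x/J_x^{++}$ is a central extension of $\sV_x$ by $\fl_{x,r:r+}$, whose commutator is the $\fl$-component of the bracket. It has odd order, so $g+h:=gh[g,h]^{-1/2}$ is an abelian group law on it.

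Let $A$ be the prime-to-$p$ torsion subgroup of $\bS(E)$. After enlarging $E$, no weight of $\bS$ in $\fn$ is trivial on $A$. Our abelian $p$-group is the direct sum of its $A$-invariants, which form $\fl_{x,r:r+}$, and a unique $A$-stable complement, which maps isomorphically onto $\sV_x$. This gives the coordinates. They are compatible with $M$, with the Galois action and with $A$-stable subquotients. They descend to $F$ by (F1).
\end{proof}

Let $\Xi_x$ be the finite, possibly empty, set of $\chi$ such that $(x,\chi)$ is a type of $L$ of class $d$. For $\chi\in\Xi_x$, write $\hat\chi$ for its inflation to $J_x^+$ through $J_x^+/J_x^{++}=L_{x,r}/L_{x,r+}$.

Let $Y\in\chi$. By Lemma \ref{lem:ad}(1),
\begin{equation}\label{eq:dual}
\fn_{x,s}\text{ and }\fn_{x,s+}\text{ are dual lattices for the pairing }Y([\cdot,\cdot])\bmod\mathfrak p.
\end{equation}
So $\chi([\cdot,\cdot]_{\fl})$ makes $\sV_x$ a symplectic space $\sV_{x,\chi}$, and $(a,v)\mapsto(\chi(a),v)$ is a surjection $J_x\to\Heis(\sV_{x,\chi})$.

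We also use the normalized Killing form of $\fh$. On opposite Chevalley root vectors its values lie in $\pm\{1,2,3\}$, and $3$ occurs only in type $G_2$. These are units by our assumptions. So $\fn_{x,0}$ and $\fn_{x,0+}$ are dual lattices for this form, and $\sQ_x=\fn_{x,0:0+}$ is a non-degenerate quadratic space. Define
\[
\epsilon_x=\ori(\fn_{x,0+}/\fn_{x,s+})\otimes\Theta(\sQ_x),
\qquad
\omega_{x,\chi}=\Omega(\sV_{x,\chi})\otimes\epsilon_x .
\]
The group $J_x$ acts on $\omega_{x,\chi}$ through the first factor, and $J_x^+$ acts by $\hat\chi$.

By functoriality, each $m\in M$ gives an isomorphism $m_*:\omega_{x,\chi}\to\omega_{mx,m\chi}$. These maps are multiplicative in $m$ and compatible with the isomorphisms $J_x\to J_{mx}$. On $\omega_{x,\chi}$ we have $m_*=\mathrm{id}$ for $m$ close to $1$. The same holds for $m\in\iota(L_{x,r})$, since $L_{x,r}$ is a pro-$p$-group that acts trivially on $\sV_x$.

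Let $x\preceq y$. Each coset $\chi'\in\Xi_y$ is a union of cosets $\chi\in\Xi_x$. As $\chi'$ varies, the $\chi$ that occur are exactly those trivial on $L_{y,r+}$.

\begin{Pro}\label{pro:trans}
For $x\preceq y$ and $\chi\subset\chi'$, there are $J_y$-linear split injections $\omega_{y,\chi'}\to\omega_{x,\chi}$. They are transitive and $M$-equivariant, and they induce isomorphisms
\[
\ind_{J_y}^{J_x}\omega_{y,\chi'}\simto\bigoplus_{\chi\subset\chi'}\omega_{x,\chi}.
\]
\end{Pro}

\begin{proof}
Put $\sW_t=\fn_{y,t+}/\fn_{x,t+}$ for $t\in\{0,s\}$. Apply \eqref{eq:dual} at both points, with the same $Y\in\chi$. It shows that $\sW_s$ is totally isotropic in $\sV_{x,\chi}$ and that $\sW_s^\perp/\sW_s=\sV_{y,\chi'}$. Likewise $\sW_0^\perp/\sW_0=\sQ_y$ in $\sQ_x$.

Applying \eqref{eq:or} to $\fn_{y,0+}/\fn_{x,s+}$ in two ways gives
\[
\ori(\fn_{y,0+}/\fn_{y,s+})\simeq\ori(\sW_s)\otimes\ori(\fn_{x,0+}/\fn_{x,s+})\otimes\ori(\sW_0).
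\]
These isomorphisms are transitive. To see this, take a lattice $\Lambda_0$ contained in all the lattices involved, and write each $\ori(\Lambda'/\Lambda)$ as $\ori(\Lambda'/\Lambda_0)\otimes\ori(\Lambda/\Lambda_0)$. By associativity of \eqref{eq:or}, all our isomorphisms then become cancellations of squares.

The second isomorphism of Proposition \ref{pro:weil} now gives $\epsilon_y\simeq\ori(\sW_s)\otimes\epsilon_x$. The first one then gives $\omega_{y,\chi'}\simto(\omega_{x,\chi})^{\sW_s}$. These maps are transitive and $M$-equivariant by construction, and they are $J_y$-linear by Lemma \ref{lem:coord}.

The induced map is surjective, because each $\omega_{x,\chi}$ is generated by its $\sW_s$-invariants and the central characters $\chi$ are distinct. There are $[\fl_{x,r}:\fl_{y,r}]$ of them. Also $[J_x:J_y]=[\fl_{x,r}:\fl_{y,r}]\,|\sW_s|$, and the rank of $\omega_{x,\chi}$ is $|\sW_s|$ times that of $\omega_{y,\chi'}$. So both sides are free of the same rank.
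\end{proof}

\subsection{The functor \texorpdfstring{$\Psi$}{Psi}}

For $\pi\in\Rep_R(G)$, put
\[
V_{x,\chi}=\Hom_{J_x}(\omega_{x,\chi},\pi),\qquad V_x=\bigoplus_{\chi\in\Xi_x}V_{x,\chi}.
\]
The group $M$ acts on this family by $m\cdot f=\pi(m)\circ f\circ m_*^{-1}$. In particular, $L_{x,r}$ acts on $V_{x,\chi}$ by $\chi$.

By Proposition \ref{pro:trans}, restriction is a bijection $\bigoplus_{\chi\subset\chi'}V_{x,\chi}\to V_{y,\chi'}$ for $x\preceq y$. The inverses of these bijections identify $V_y$ with $V_x^{L_{y,r+}}$, so Proposition \ref{pro:glue} applies. We obtain an object $\Psi(\pi)=\varinjlim V_x$ of $\Rep^d_R(M)$ whose eigenspaces are
\begin{equation}\label{eq:psi}
\Hom_{L_{x,r}}(\chi,\Psi\pi)=\Hom_{J_x}(\omega_{x,\chi},\pi),\qquad\chi\in\Xi_x.
\end{equation}
By \eqref{eq:psi}, the functor $\Psi$ is exact. It commutes with direct sums and with extension of scalars. The $L$-module underlying $\Psi\pi$ depends only on the $H$-module underlying $\pi$.

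Consider the finitely generated projective modules
\[
P_{x,\chi}=\ind_{L_{x,r}}^L\chi,\qquad Q_{x,\chi}=\ind_{J_x}^H\omega_{x,\chi}.
\]
Let $\cD(\bL,d)\subset\Rep_R(H)$ consist of the quotients of direct sums of modules $Q_{x,\chi}$.

\begin{Lem}\label{lem:int}
Let $(\bL',d')\in\cP(c)$, and let $(y,\chi')$ be a type of $L'$ of class $d'$, with associated groups $J'_y\supset J'^+_y$. Let $\chi\in\Xi_x$ and $g\in H$. Suppose that $\hat\chi$ and ${}^g\hat\chi'$ agree on the intersection of their domains. Then $J_xgJ'_y$ contains an element $h$ with $h(\bL',d')=(\bL,d)$ and $\chi\cap h\chi'\neq\emptyset$. If $(\bL',d')=(\bL,d)$, then $h\in L$.
\end{Lem}

\begin{proof}
The product of the idempotents of $\hat\chi$ and ${}^g\hat\chi'$ is non-zero. The first idempotent is the sum of the idempotents of the extensions of $\hat\chi$ to $H_{x,s+}$. These extensions are represented by the elements of $\chi+\fn^*_{x,-s}$. The same applies to the second idempotent. So two of these extensions agree on $H_{x,s+}\cap H_{gy,s+}$, and (F2) provides
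\[
X\in(\chi+\fn^*_{x,-s})\cap g(\chi'+\fn'^*_{y,-s}).
\]
We have $H_{x,s}=J_xL_{x,s}$, and $L_{x,s}$ preserves $\chi$. So Lemma \ref{lem:ad}(2) gives $X=jY=gj'Y'$, with $j\in J_x$, $j'\in J'_y$, $Y\in\chi$ and $Y'\in\chi'$. Put $h=j^{-1}gj'$. The uniqueness in Proposition \ref{pro:levi}, applied to $Y=hY'$, gives $h(\bL',d')=(\bL,d)$. The last assertion holds because the stabilizer of $(\bL,d)$ is $\bL$.
\end{proof}

\begin{Cor}\label{cor:D}
We have $\Rep^c_R(H)=\prod_{(\bL,d)\in\cP(c)/H}\cD(\bL,d)$.
\end{Cor}

\begin{proof}
The group $H_{x,r}\subset J_x^+$ acts on $\omega_{x,\chi}$ by a type of class $c$, so $Q_{x,\chi}\in\Rep^c_R(H)$. By Lemma \ref{lem:int} and Mackey's formula, there are no non-zero maps between the modules $Q$ attached to non-conjugate pairs. It remains to see that all these modules together generate $\Rep^c_R(H)$.

A non-zero object $\pi$ has a non-zero eigenspace for a type of class $c$ at some point $x$. This eigenspace contains an eigenvector for $H_{x,s+}$, whose character is represented by some $X\in\fh^*_{x,-r}$ of class $c$. Let $(\bL,d)$ be the pair given by Proposition \ref{pro:levi}. Then $x\in\BT(\bL)$, and $J_x^+$ acts on our vector by $\hat\chi$, where $\chi=X+\fl^*_{x,(-r)+}$. Hence $\Hom_{J_x}(\omega_{x,\chi},\pi)\neq0$.
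\end{proof}

\subsection{The equivalence}

\begin{Pro}\label{pro:H}
For $G=H$, the functor $\Psi:\cD(\bL,d)\to\Rep^d_R(L)$ is an equivalence.
\end{Pro}

\begin{proof}
Fix $y\in\BT$ and $\chi'\in\Xi_y$, and put $\pi=Q_{y,\chi'}$. Let $f_y:\omega_{y,\chi'}\to\pi$ be the tautological inclusion. By \eqref{eq:psi}, there is a map $u:P_{y,\chi'}\to\Psi\pi$ that sends the standard generator $v_0$ to $f_y$. We claim that $u$ is an isomorphism.

The claim implies the proposition. Indeed, $\Psi$ is exact and commutes with sums. By the claim and \eqref{eq:psi}, it sends a family of finitely generated projective generators fully faithfully onto another such family.

To prove the claim, we show that $u$ is bijective on the $\chi$-eigenspace of $L_{x,r}$, for every $x\in\BT$ and $\chi\in\Xi_x$. Let $e_{x,\chi}$ be the projector onto this eigenspace. On the source, the eigenspace has a basis of vectors $e_{x,\chi}lv_0$, indexed by the double cosets $L_{x,r}lL_{y,r}$ with $\chi\cap l\chi'\neq\emptyset$. On the target, it is
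\[
\Hom_{J_x}(\omega_{x,\chi},\pi)=\bigoplus_{g\in J_x\backslash H/J_y}N_g,
\qquad N_g\simeq\Hom_{J_x\cap{}^gJ_y}(\omega_{x,\chi},{}^g\omega_{y,\chi'}).
\]
Here $N_g$ consists of the maps supported on $J_xgJ_y$, that is, with values in $\sum_{j\in J_x}jg\,\omega_{y,\chi'}$. It is a finitely generated projective $R$-module, and its formation commutes with extension of scalars.

By Lemma \ref{lem:int}, $N_g=0$ unless the double coset contains one of the above elements $l$. By Lemma \ref{lem:conv}, applied to $x$ and $ly$, distinct double cosets in $L$ remain distinct in $H$. So we must show that $u(e_{x,\chi}lv_0)$ is a basis of $N_l$. Replacing $(y,\chi')$ by its translate under $l$, we may assume $l=1$. Pick $Y\in\chi\cap\chi'$. It suffices to prove the following.
\begin{enumerate}
\item[(a)] If $R$ is an algebraically closed field, then $\dim N_1\leq1$.
\item[(b)] The element $e_{x,\chi}\cdot f_y$ lies in $N_1$, and it is non-zero if $R$ is a field.
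\end{enumerate}

\emph{Proof of} (a). Let $\sW$ be the image of $\fn_{x,s}\cap\fn_{y,s+}$ in $\sV_{x,\chi}$. By \eqref{eq:dual} at $x$ and $y$, the space $\sW^\perp$ is the image of $\fn_{x,s}\cap\fn_{y,s}$. By (F1), the images of $J_x\cap J_y^{++}$ and of $J_x\cap J_y$ in $\sV_x$ contain $\sW$ and $\sW^\perp$ respectively. By the Stone--von Neumann theorem, the space of invariants of $J_x\cap J_y^{++}$ in $\omega_{x,\chi}$ is therefore zero or irreducible under $J_x\cap J_y$. The same holds for the invariants of $J_y\cap J_x^{++}$ in $\omega_{y,\chi'}$. Any element of $N_1$ factors through the first space and takes values in the second. We conclude by Schur's lemma.

\emph{Proof of} (b). For $z\in[y,x]$ we have $Y\in\fl^*_{z,-r}$. Let $\chi_z\in\Xi_z$ be its coset, and put
\[
f_z=e_{z,\chi_z}\cdot f_y\in\Hom_{J_z}(\omega_{z,\chi_z},\pi).
\]
We show, moving from $y$ to $x$, that $f_z$ is supported on $J_zJ_y$ and that it is non-zero over a field. Assume this for $z$, and let $z'\in[z,x]$ be comparable with $z$. By Lemma \ref{lem:conv} and (F2), we have $f_{z'}=e_{z',\chi_{z'}}\cdot f_z$.

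Suppose first that $z\preceq z'$. Then $f_{z'}$ is the restriction of $f_z$ to $\omega_{z',\chi_{z'}}$. It is supported on $J_zJ_y$, which lies in $J_{z'}J_y$ by Lemma \ref{lem:conv}. Over a field, $f_z$ is injective because its source is irreducible. So $f_{z'}\neq0$.

Suppose now that $z'\preceq z$. Then $f_z$ is a sum of restrictions of maps on the modules $\omega_{z',\theta}$ with $\theta\subset\chi_z$, and $f_{z'}$ is the term with $\theta=\chi_{z'}$. Since $L_{z',r}$ acts on $\omega_{z',\theta}$ by $\theta$, we get
\[
f_{z'}|_{\omega_{z,\chi_z}}=\frac1{[L_{z',r}:L_{z,r}]}\sum_{l\in L_{z',r}/L_{z,r}}\chi_{z'}(l)^{-1}\,\pi(l)\circ f_z .
\]
As $\omega_{z,\chi_z}$ generates $\omega_{z',\chi_{z'}}$ under $J_{z'}$, the map $f_{z'}$ is supported on $J_{z'}J_y$.

The group $L_{z',r}$ is central in $J_{z'}/J_{z'}^{++}$, so it normalizes $J_z$. The term indexed by $l$ is thus supported on $J_zlJ_y$. If this double coset is $J_zJ_y$, then Lemma \ref{lem:conv} gives $l\in L_{z,r}(L_{y,r}\cap L_{z',r})=L_{z,r}$. So the term $l=1$ is the only one supported on $J_zJ_y$, and $f_{z'}\neq0$ over a field.
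\end{proof}

\begin{The}\label{thm:main}
For any $G$ as in \ref{ss:fam}, the functors $\Psi$ induce an equivalence
\[
\Rep^c_R(G)\simto\prod_{(\bL,d)\in\cP(c)/G}\Rep^d_R(M).
\]
\end{The}

\begin{proof}
The group $G$ permutes the factors in Corollary \ref{cor:D}. The stabilizer of the $H$-orbit of $(\bL,d)$ is $G'=\iota(H)M$. The multiplication $\bH\times\bL/Z(\bH)\to\bH_{\rm ad}$ is smooth, so the map $H\times M\to G$ is open. In particular $G'$ is open. By Clifford theory, $\Rep^c_R(G)$ is then equivalent to the product over $\cP(c)/G$ of the categories of smooth $G'$-modules that lie in $\cD(\bL,d)$ as $H$-modules. The equivalence takes the $\cD(\bL,d)$-components, and its inverse is compact induction. By \eqref{eq:psi}, the functor $\Psi$ attached to $(\bL,d)$ kills the other components.

The group $G'$ is the quotient of $H\rtimes M$ by $\{(l^{-1},\iota(l)):l\in L\}$. So a $G'$-module is an $H$-module with a semilinear action of $M$, such that $\iota(l)$ and $l$ act in the same way for $l\in L$.

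An $m$-semilinear map $\phi:\pi\to\pi'$ between objects of $\cD(\bL,d)$ induces an $m$-semilinear map $\Psi\pi\to\Psi\pi'$, by $f\mapsto\phi\circ f\circ m_*^{-1}$. This is compatible with composition. It is a bijection between semilinear maps, by Proposition \ref{pro:H} applied to the twist of $\pi$ by $m$. It follows that $\Psi$ is fully faithful on $G'$-modules.

Now let $V\in\Rep^d_R(M)$, and write $V=\Psi\pi$ as an $L$-module. By the above bijection, the action of $M$ on $V$ lifts uniquely to an action on $\pi$, which makes $\pi$ a $G'$-module. For $f\in V_{x,\chi}$ and $w\in\omega_{x,\chi}$, we have $\pi(m)f(w)=(m\cdot f)(m_*w)$. So $f(w)$ is fixed by open subgroups of $H$ and of $M$, and hence by an open subgroup of $G'$. These vectors generate $\pi$, which is therefore smooth.
\end{proof}

Let $\Phi:\Rep^d_R(M)\to\Rep_R(G)$ be the corresponding component of the inverse equivalence. It is left adjoint to $\Psi$. Let $K\subset M$ be an open subgroup that fixes $x\in\BT$ and contains $\iota(L_{x,r})$. Let $\rho$ be a smooth $K$-module which is the sum of its eigenspaces $\rho_\chi$ for $\chi\in\Xi_x$. Put
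\[
\tilde K=\iota(J_x)K,\qquad\tilde\rho=\bigoplus_{\chi\in\Xi_x}\rho_\chi\otimes\omega_{x,\chi}.
\]
Let $J_x$ act on the second factors, and let $m\in K$ act by $\rho(m)\otimes m_*$. The two resulting actions of $L_{x,r}=J_x\cap\iota^{-1}(K)$ agree, so $\tilde\rho$ is a $\tilde K$-module.

\begin{Pro}\label{pro:ind}
We have $\Phi(\ind_K^M\rho)\simeq\ind_{\tilde K}^G\tilde\rho$. In particular, if $\ind_K^M\rho$ is irreducible, then so is $\ind_{\tilde K}^G\tilde\rho$.
\end{Pro}

\begin{proof}
For every $\pi\in\Rep_R(G)$, we have $\Hom_{\tilde K}(\tilde\rho,\pi)=\Hom_K(\rho,V_x)=\Hom_K(\rho,\Psi\pi)$. So both sides represent the same functor.
\end{proof}

\subsection{Proofs of Theorem \ref{A} and Corollary \ref{cor:E}}

We return to a reductive group $\bG$ satisfying $(*)$. If $\bH$ is one of its simple factors, the group $M$ of \ref{ss:fam} is the group of points of the centralizer $\bM$ in $\bG$ of the image of the Weil restriction of $\bS$. This is a proper twisted Levi subgroup, so Theorem \ref{thm:main} gives Theorem \ref{B}.

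Call a representation of $G$ \emph{isolated} if, for every simple factor $\bH$, all its components of non-isolated class vanish.

\begin{The}\label{thm:iter}
The category $\Rep_R(G)$ is equivalent to a product of direct factors $\mathcal C_i\subset\Rep_R(M_i)$, where each $\bM_i$ is a twisted Levi subgroup of $\bG$ and each $\mathcal C_i$ consists of isolated representations.
\end{The}

\begin{proof}
We argue by induction on $\dim\bG$. Take the common refinement of the decompositions of $\Rep_R(G)$ attached to the simple factors. Each piece either consists of isolated representations, or is a direct factor of some $\Rep^c_R(G)$ with $c$ not isolated. In the second case, Theorem \ref{thm:main} identifies it with a product of direct factors of categories $\Rep_R(M)$, with $\dim\bM<\dim\bG$.

The simple factors of $\bM$ are those of $\bL$ together with the other simple factors of $\bG$. Those of $\bL$ are tamely ramified and not of type $G_2$. So $\bM$ satisfies $(*)$, and the induction hypothesis applies.
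\end{proof}

\begin{Cor}\label{cor:good}
If $p$ is good for $\bG$, then the objects of $\mathcal C_i$ have depth $0$ on every simple factor of $\bM_i$ other than those of type $A_{n-1}$ with $p\mid n$.
\end{Cor}

\begin{proof}
The prime $p$ is good for $\bM_i$, hence very good for the factors in question. We apply Proposition \ref{pro:vg} and Lemma \ref{lem:dec}.
\end{proof}

This proves Theorem \ref{A}. For Corollary \ref{cor:E}, note that a block is indecomposable, so it lies in a single $\mathcal C_i$. In the cases listed there, the only possible factors of type $A_{n-1}$ with $p\mid n$ are $A_4$ for $p=5$ and $A_6$ for $p=7$. The subdiagrams of $E_6$ and $E_7$ with a component $A_4$ have type $A_4$, $A_4A_1$ or $A_4A_2$. The subdiagrams of $E_7$ and $E_8$ with a component $A_6$ have type $A_6$ or $A_6A_1$. The corollary follows.

\end{document}
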